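# Screening of the impurity spin in the Kondo and Anderson models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A single magnetic impurity is coupled to a half-infinite chain of free electrons, with the Fermi energy inside the band. We treat the Kondo model for every antiferromagnetic coupling and the Anderson model for every nonzero interaction. We prove that all ground states of the infinite system are spin singlets, so that no local moment survives. We further show that the impurity spin correlation decays in imaginary time at least as $\tau^{-2+\eta}$ for every $\eta>0$, uniformly in the temperature. In particular, the impurity susceptibility stays bounded down to zero temperature.

## 1 Introduction and main results

The susceptibility of a free spin diverges as the inverse temperature. If the spin is coupled antiferromagnetically to the electrons of a metal, however weakly, it is expected to be screened, and the susceptibility saturates. This is the Kondo effect. It is out of reach of perturbation theory, which diverges logarithmically [14]. The accepted picture rests on Wilson's numerical renormalization group [23], on Nozières' Fermi liquid theory [19], and on the Bethe ansatz for a linearized band [5, 22].

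The closest rigorous work concerns hierarchical versions of the model [6, 11] and finite systems, for which Mattis [17] showed that the ground state is a singlet. His theorem does not imply screening, since the partner of the impurity spin may recede to infinity with the volume. Outside a perturbative range of parameters we know of no proof that the moment is absent in infinite volume, or that the susceptibility is bounded. Both statements are proved here.

The conduction electrons live on the sites $x=1,2,\dots$ and are described by fermion operators $c_{x\alpha}$, $\alpha=\pm1$. With $\sigma^a$ the Pauli matrices, we set

$$n_x=\sum_\alpha c^*_{x\alpha}c_{x\alpha},\qquad \sigma^a_x=\sum_{\alpha,\alpha'}c^*_{x\alpha}\sigma^a_{\alpha\alpha'}c_{x\alpha'},\qquad B_{yx}=\sum_\alpha c^*_{y\alpha}c_{x\alpha},$$

and $K_x=B_{x+1,x}+B_{x,x+1}$. The Hamiltonian is

$$H=V+\sum_{x\ge1}(w_xn_x-t_xK_x).\tag{1.1}$$

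The impurity sits at $x=0$ and is of one of two kinds.

**(K)** In the Kondo model it is a spin $1/2$ with Pauli matrices $\sigma_0^a$, and $V=\frac J4\,\sigma_0\cdot\sigma_1$ with $J>0$.

**(A)** In the Anderson model [3] it is a further orbital, and $V=w_0n_0+\frac U2n_0(n_0-1)-t_0K_0$ with $t_0>0$ and $U\ne0$.

The $w_x$ are real and include the chemical potential. We assume throughout:

**(H.1)** $t_x>0$ for all $x$, and there is $x_0\ge1$ with $t_x=1$ and $w_x=-\mu$ for $x\ge x_0$.

**(H.2)** $|\mu|<2$.

The Fermi velocity is $v=\sqrt{4-\mu^2}$. The restriction of $H$ to the sites $0,\dots,L$ is denoted by $H_L$, and twice the spin in $[0,\ell]$ by

$$M^a_\ell=\sum_{x=0}^\ell\sigma_x^a,\qquad M_\ell=M^3_\ell .$$

The formal sum (1.1) generates a dynamics on the quasi-local algebra. A state $\omega$ is a *ground state* if

$$\omega(A^*[H,A])\ge0\quad\text{for all local }A.\tag{1.2}$$

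In its GNS representation $(\mathcal H,\Omega)$ the dynamics has a generator $H_\omega\ge0$ with $H_\omega\Omega=0$ [8, Proposition 5.3.19]. Let $P$ be the projection onto $\ker H_\omega$. Every unit vector in $P\mathcal H$ again defines a ground state.

**Theorem 1.1.** *In the models (K) and (A) every ground state is invariant under spin rotations. In particular $P\sigma_0^aP=0$.*

A few words on the hypotheses are in order. No parameter is required to be small, and particle-hole symmetry is not needed. (H.2) says that the host is a metal.

An impurity coupled to one orbital of an arbitrary host takes the form (1.1) after tridiagonalization. (H.1) holds for an impurity on $\mathbb Z$ or on a regular tree. It also holds for every local density of states $\sqrt{4-E^2}/p(E)$ with a polynomial $p>0$ on $[-2,2]$, see [20, Section 2.6]. These densities include the semi-elliptic band and are dense among all probability densities on $[-2,2]$. Our proof does not cover the exactly flat band, nor densities with interior van Hove singularities such as that of $\mathbb Z^3$.

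Hiroshima and Spohn [13] determined the ground state multiplet of a spin $1/2$ coupled to the radiation field. They bound the number of field quanta in an arbitrary ground state by the pull-through formula. They expand the semigroup into terms which share one algebraic structure in the spin. Finally they identify the multiplet through the quantization of angular momentum.

We follow them in using the pull-through formula and this quantization, with the opposite outcome. In a Fermi sea the overlap with the free ground state vanishes in general [4], so counting quanta is of no use. We therefore apply the pull-through formula to the *spin* of the quanta, for which the infrared divergence cancels. We find that $PM_\ell P$ converges to an operator with integer spectrum, and that it can do so only by oscillating around its limit. For antiferromagnetic coupling the expansion of the semigroup shows that the approach must be one-sided. The two facts are compatible only if the moment is zero.

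To state the result at positive temperature, let

$$C_{L,\beta}(\tau)=\frac{\operatorname{Tr}\big(e^{-(\beta-\tau)H_L}\sigma_0^3e^{-\tau H_L}\sigma_0^3\big)}{\operatorname{Tr}e^{-\beta H_L}},\qquad \chi(\beta)=\limsup_{L\to\infty}\int_0^\beta C_{L,\beta}(\tau)\,d\tau .$$

Thus $\chi$ is the linear response of $\sigma_0^3$ to a field acting on the impurity. For a free spin $\chi(\beta)=\beta$.

**Theorem 1.2.** *In the models (K) and (A), for every $\eta>0$ there is a constant $C_\eta$ such that*

$$\limsup_{L\to\infty}C_{L,\beta}(\tau)\le C_\eta(1+\tau)^{-2+\eta}\qquad\text{for all }\beta>0,\ 0\le\tau\le\beta/2.\tag{1.3}$$

*Consequently $\sup_{\beta>0}\chi(\beta)<\infty$.*

Up to $\eta$, the exponent is the one predicted by Fermi liquid theory. The constant comes from a compactness argument, so we obtain no estimate of the Kondo temperature.

## 2 Ground state properties

Constants $c,C>0$ may depend on the parameters of $H$, but never on $L$ or $\beta$. Two standard facts are used repeatedly.

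First, Gibbs states and KMS states satisfy

$$\omega(A^*[H,A])\ge-\|A\|^2/\beta\tag{2.1}$$

by the energy-entropy inequality [8, Theorem 5.3.15]. Hence their limit points for $L,\beta\to\infty$ are ground states of $H$. This remains true if $H$ carries a perturbation whose commutator with each local $A$ tends to zero. At fixed $\beta$ the limit points are KMS states [8, Proposition 5.3.25].

Second, for local $A$ and small $|z|$ the commutator series for $e^{zH_L}Ae^{-zH_L}$ converges in norm, uniformly in $L$ and in bounded magnetic fields [8, Theorem 6.2.4]. By Hölder's inequality, time-ordered correlation functions are bounded by the product of the norms in their tube of analyticity. So if Gibbs states converge to a ground state, then by Vitali's theorem their imaginary-time correlations converge to

$$\langle\Omega,A_0e^{-s_1H_\omega}A_1\cdots e^{-s_kH_\omega}A_k\Omega\rangle .$$

### 2.1 Pull-through estimates

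Let $b=(b_x)_{x\ge0}$ be real and finitely supported, and put

$$H^b=H-\sum_xb_x\sigma_x^3,\qquad\delta=\sum_x|b_{x+1}-b_x| .$$

In this subsection $\omega$ is a KMS state of $H^b$ with $\beta<\infty$, or a ground state, in which case $\beta=\infty$. We fix $\alpha$ and write $c_x=c_{x\alpha}$. Let $x_*=1$ in (K) and $x_*=0$ in (A). For $x>x_*$ the pull-through formula reads

$$c_xH^b=H^bc_x+(hc)_x,\qquad(hc)_x=-t_xc_{x+1}-t_{x-1}c_{x-1}+(w_x-\alpha b_x)c_x.\tag{2.2}$$

The dynamics is unitary for the scalar product $(A',A)=\omega(AA'^*+A'^*A)$. Its self-adjoint generator is $\mathcal LA=[A,H^b]$, and the $c_x$ are orthonormal. We define

$$G_{xy}(z)=(c_y,(z-\mathcal L)^{-1}c_x).$$

**Lemma 2.1.** *Let $m\ge x_*$ and $z=i\nu\neq0$. Let $\phi$ be the square summable solution of $(z-h)\phi=0$ on $x>m$ with $\phi_m=1$, and let $G^D$ be the resolvent of $h$ restricted to $x>m$. Then, for $x>m$,*

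$$G_{xx}=G^D_{xx}+\phi_x^2G_{mm},\qquad|G_{mm}|\le\Big(|\nu|\sum_{y\ge m}|\phi_y|^2\Big)^{-1}.\tag{2.3}$$

*Proof.* By Bessel's inequality $G_{xy}$ is square summable in each variable. By (2.2) it solves $(z-h)G=\delta_{xy}$ in each variable, as long as that variable exceeds $m$. Hence $G_{my}=\phi_yG_{mm}$ and $G_{xy}=G^D_{xy}+\phi_xG_{my}$, which gives the identity. The bound follows from

$$|\operatorname{Im}G_{mm}|=|\nu|\,\|(z-\mathcal L)^{-1}c_m\|^2\ge|\nu|\sum_{y\ge m}|G_{my}|^2 .\qquad\text{QED}$$

For $\nu=\operatorname{Im}z\ne0$ let $\lambda(z)$ be the root of $\lambda+\lambda^{-1}=-(z+\mu)$ with $|\lambda|<1$. With $\theta=\arg\lambda$ we have

$$(|\lambda|^{-1}-|\lambda|)\sin\theta=\nu,\qquad(|\lambda|^{-1}+|\lambda|)\cos\theta=-\mu-\operatorname{Re}z.$$

By (H.2), for small $|\operatorname{Re}z|$,

$$\frac c{1+|\nu|}\le|\lambda|\le\frac1{1+|\nu|/2},\qquad\operatorname{sgn}(\nu)\operatorname{Im}\lambda\ge c|\lambda|,\qquad|1-\lambda^2|\ge c.\tag{2.4}$$

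We write $\int d_\beta\nu$ for $\beta^{-1}$ times the sum over the odd multiples of $\pi/\beta$, and for $(2\pi)^{-1}\int d\nu$ if $\beta=\infty$. Then

$$\int|\lambda|^{2k}d_\beta\nu\le C/k,\qquad k\ge1.\tag{2.5}$$

Let $\bar\sigma_\beta(\bar b)$ be the value of $\sigma_x^3$ in the homogeneous free chain on $\mathbb Z$ with constant field $\bar b$. Its density of states at the Fermi energy is $1/(\pi v)$. Therefore

$$\bar\sigma_\beta(\bar b)=\frac{2\bar b}{\pi v}(1+o(1))\quad\text{as }\bar b\to0,\ \beta\to\infty,\tag{2.6}$$

where $\beta=\infty$ is allowed.

**Lemma 2.2.** *Let $\delta$ be sufficiently small and $m\ge x_0$. Then $|G_{mm}(i\nu)|\le C/(1+|\nu|)$. If $b_x=\bar b$ for $m<x\le\ell$, then for $m\le j\le\ell$*

$$\big|\omega(M_\ell-M_j)-(\ell-j)\bar\sigma_\beta(\bar b)\big|\le C\delta+\frac C{j-m+1}.\tag{2.7}$$

*Proof.* We may take $\nu>0$. Put $\lambda_x=\lambda(i\nu+\alpha b_x)$ and $q_x=\phi_x/\phi_{x-1}$. For $x>m$,

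$$q_x=(\lambda_x+\lambda_x^{-1}-q_{x+1})^{-1},$$

and $q_x=\lambda_x$ for large $x$. The map $q_{x+1}\mapsto q_x$ sends the upper half plane into itself and fixes $\lambda_x$. It does not increase the hyperbolic distance $d$. Since $d\lambda/dz=\lambda^2/(1-\lambda^2)$, (2.4) gives

$$d(q_x,\lambda_x)\le\sum_{y\ge x}d(\lambda_y,\lambda_{y+1})\le C\delta.\tag{2.8}$$

Multiplying the equation for $\phi$ by $\bar\phi_x$ and summing yields $\nu\sum_{x>m}|\phi_x|^2=\operatorname{Im}q_{m+1}$. By (2.3), (2.4) and (2.8),

$$|G_{mm}|\le(\nu+\operatorname{Im}q_{m+1})^{-1}\le C/(1+\nu).$$

In particular, for $x\ge x_0$ the spectral measure of $c_x$ with respect to $\mathcal L$ has no atom at zero. The KMS condition, or positivity of the energy if $\beta=\infty$, therefore gives

$$\omega(c_x^*c_x)=(c_x,(1+e^{\beta\mathcal L})^{-1}c_x)=\tfrac12+\int G_{xx}(i\nu)\,d_\beta\nu,\tag{2.9}$$

with symmetric summation over $\nu$.

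Now let $\lambda=\lambda(i\nu+\alpha\bar b)$. On $[m,\ell+1]$ we have

$$\phi_x=\frac{\lambda^{x-m}+\rho\lambda^{2\ell-x-m}}{1+\rho\lambda^{2(\ell-m)}},\qquad\rho=\frac{\lambda(q_{\ell+1}-\lambda)}{1-\lambda q_{\ell+1}},$$

and $|\rho|\le C\delta|\lambda|^2$ by (2.8). Let $g=(\lambda-\lambda^{-1})^{-1}$, which is the diagonal Green function of the homogeneous chain. The kernel

$$g_{xy}=g\,(\lambda^{|x-y|}+\rho\lambda^{2\ell-x-y})$$

solves $(z-h)g_{\cdot y}=\delta_y$ on $(m,\ell]$ and is proportional to $\phi_x$ for $x\ge y$. Hence $G^D_{xy}=g_{xy}-\phi_x\phi_yg_{mm}$ on $(m,\ell]$, and

$$G_{xx}=g+g\rho\lambda^{2(\ell-x)}+\phi_x^2(G_{mm}-g_{mm}).$$

We sum the geometric series, using $|1-\lambda^2|\ge c$, and obtain

$$\Big|\sum_{j<x\le\ell}(G_{xx}-g)\Big|\le C\delta|\lambda|^2+C|\lambda|^{2(j-m+1)}+C\delta(\ell-m)|\lambda|^{2(\ell-m)}.$$

Then (2.7) follows from (2.5) and (2.9), applied to both values of $\alpha$. QED

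### 2.2 Total spin

In this subsection $b=0$ and $\omega$ is a ground state.

**Lemma 2.3.** *The limits $Q^a=\lim_{\ell\to\infty}PM_\ell^aP$ exist in norm. Suppose that for some $\Phi\in\mathcal H$ the numbers $p_\ell=\langle\Phi,PM_\ell\Omega\rangle$ are real and that $p_\ell-p_\infty$ does not change sign. Then $p_0=0$.*

*Proof.* By symmetry it suffices to treat $a=3$. Put $m=x_0$ and $\lambda=\lambda(i\nu)$, and define

$$D(\nu)=\sum_\alpha\alpha\,P\big[c_{m\alpha}(i\nu-H_\omega)^{-1}c^*_{m\alpha}+c^*_{m\alpha}(i\nu+H_\omega)^{-1}c_{m\alpha}\big]P .$$

For a unit vector $\Psi\in P\mathcal H$, the expectation $\langle\Psi,D\Psi\rangle$ is the difference of the two Green functions $G_{mm}$ in the ground state defined by $\Psi$. Hence $\|D(\nu)\|\le C/(1+|\nu|)$ by Lemma 2.2.

The term $G^D$ in (2.3) does not depend on the spin. So (2.9) and polarization give

$$P\sigma_x^3P=\frac1{2\pi}\int\lambda^{2(x-m)}D(\nu)\,d\nu,\qquad x>m.$$

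Summing over $x$, we see that $Q^3$ exists and that

$$PM_{m+j}P-Q^3=-\frac1{2\pi}\int\frac{\lambda^{2j+2}}{1-\lambda^2}D(\nu)\,d\nu,\qquad j\ge0.\tag{2.10}$$

This is the Friedel oscillation of the spin density.

Next we determine $D$ for large $\nu$. At the site $x_*$ the Green function is

$$z^{-1}+z^{-2}(c_{x_*},\mathcal Lc_{x_*})+O(|z|^{-3}).$$

The second coefficient is the expectation of $w_1+\alpha\frac J4\sigma_0^3$ in (K), and of $w_0+Uc^*_{0,-\alpha}c_{0,-\alpha}$ in (A). We transfer this to the site $m$ by (2.3), using $\phi_x/\phi_{x-1}=-t_{x-1}z^{-1}(1+O(|z|^{-1}))$. The result is

$$D(\nu)=\nu^{-2k}\big(\kappa\,P\sigma_0^3P+O(|\nu|^{-1})\big),\qquad k=m-x_*+1,\tag{2.11}$$

with a constant $\kappa\ne0$.

Replacing $\Phi$ by $-\Phi$ if necessary, assume $p_\ell\ge p_\infty$. Put $f(\nu)=\langle\Phi,D(\nu)\Omega\rangle$. For $|\zeta|<1$, (2.10) gives

$$F(\zeta)=\sum_{j\ge0}(p_{m+j}-p_\infty)\zeta^j=-\frac1{2\pi}\int\frac{f(\nu)\,d\nu}{(1-\lambda^2)(\lambda^{-2}-\zeta)}.$$

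The right side is a Cauchy integral over the two smooth arcs $\lambda(i\nu)^{-2}$, $\pm\nu>0$, which run from the unit circle to infinity. By (2.4) their closures do not meet $[0,\infty)$.

Pringsheim's theorem [21, Section 7.21] states that a power series with nonnegative coefficients and finite radius of convergence $r$ is singular at $\zeta=r$. Hence $F$ is entire. The complement of the arcs is connected, so the Cauchy integral has no jump across them.

If $\mu\ne0$, the arcs are disjoint, and thus $f=0$. If $\mu=0$, they coincide, because $\lambda(-i\nu)^2=\lambda(i\nu)^2$, and thus $f(\nu)+f(-\nu)=0$. In both cases the even part of $f$ vanishes. By (2.11), $p_0=0$. QED

The next lemma says that the $Q^a$ generate the spin rotations. It is a form of Coleman's theorem [9].

**Lemma 2.4.** *If $A$ is localized in $[0,\ell]$, then*

$$P[M^a_\ell,A]P=[Q^a,PAP].\tag{2.12}$$

*The spectrum of $Q^3$ is contained in $\mathbb Z$.*

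*Proof.* We first show that, for large $\ell$,

$$\pm M_\ell\le\ell H_\omega+C.\tag{2.13}$$

Let $E$ be the bottom of the spectrum of $H_\omega\mp M_\ell/\ell$, and choose unit vectors $\Psi_n$ with $(H_\omega\mp M_\ell/\ell-E)\Psi_n\to0$. A limit point $\omega'$ of the corresponding states satisfies (1.2) for $H\mp M_\ell/\ell$. Since $H_\omega\ge0$, we have $E\ge-|\omega'(M_\ell)|/\ell$. By (2.6) and (2.7) with $j=m=x_0$, we have $|\omega'(M_\ell)|\le C$. This proves (2.13).

Put $\Sigma_R=R^{-1}\sum_{R\le\ell<2R}M_\ell$ and let $\Psi\in P\mathcal H$ be normalized. By (2.13),

$$\|(1+RH_\omega)^{-1/2}\Sigma_R\Psi\|\le C.$$

The double commutator of $H$ with $\Sigma_R$ is a sum of $R$ terms of norm $O(R^{-2})$. Hence

$$\|H_\omega^{1/2}\Sigma_R\Psi\|^2=\tfrac12\langle\Psi,[\Sigma_R,[H,\Sigma_R]]\Psi\rangle\le C/R .$$

Since $1\le(1+y)^{-1}+y$ for $y\ge0$, the vectors $\Sigma_R\Psi$ are bounded. Their components with energy above any fixed positive value tend to zero, and $P\Sigma_R\Psi\to Q^3\Psi$. Thus $\Sigma_R\Psi\to Q^3\Psi$ weakly.

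For $R\ge\ell$ we have $[\Sigma_R,A]=[M_\ell,A]$. This gives (2.12) for $a=3$, and by symmetry for every $a$.

Taking $A=M_\ell^{a'}$ and $\ell\to\infty$ yields $[Q^1,Q^2]=2iQ^3$ and its cyclic permutations. The bounded self-adjoint operators $Q^a/2$ therefore generate a representation of $SU(2)$. QED

### 2.3 Expansion of the semigroup

Fix $L$, $\beta$, $\ell_0$ and a number $b\ge0$. In this subsection $\langle\cdot\rangle$ is the Gibbs state of $H_L-bM_{\ell_0}$. The sign structure below is that of Lieb and Mattis [16, 17]. Its refinement to planar loops follows the treatment of antiferromagnetic spin chains in [1, 2].

In (K) we represent the spin by an orbital with $n_0=1$. Then

$$\sigma_0\cdot\sigma_1=2-n_1-2X_0,\qquad X_0=B_{01}B_{10}.$$

In both models, therefore,

$$H_L=\mathcal D-\sum_jr_jX_j,\qquad r_j>0.\tag{2.14}$$

Here $\mathcal D$ is a function of the $n_x$. Each $X_j$ is a hop $B_{yx}$ with $|x-y|=1$, or the double hop $X_0$. This is the only place where the sign of $J$ enters.

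We use the occupation basis in which all creation operators with $\alpha=+1$ stand to the left of those with $\alpha=-1$, each group in increasing order of $x$. In this basis $c^*_{y\alpha}c_{x\alpha}$ has matrix elements $0$ and $1$ for $|x-y|=1$.

Expand the partition function in the $X_j$. Call the times and types of the hops, together with the occupation numbers $n_x(s)$, a *history*. Its weight $\prod r_j\,e^{-\int\mathcal D\,ds}$ is positive.

On the cylinder $[-\frac12,L+\frac12]\times\mathbb R/\beta\mathbb Z$, draw a vertical segment wherever $n_x(s)=1$ and a horizontal segment at each hop. The two hops of $X_0$ are drawn one just above the other. A hop changes the parity of both occupation numbers, so exactly one vertical segment ends at each of its ends. We obtain finitely many disjoint simple closed curves $\gamma$.

A hop acts on the two occupation numbers in one of four ways:

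- For $(1,0)\to(0,1)$ and $(2,1)\to(1,2)$, the two vertical segments lie on opposite sides of the hop and carry equal spins.
- For $(1,1)\to(0,2)$ and $(2,0)\to(1,1)$, they lie on the same side and carry opposite spins.

Read spin $+1$ as "upward". Then the spin configurations compatible with a history are precisely the orientations of its curves, and each has matrix element $1$.

A curve $\gamma$ cuts the cylinder into two parts. Let $I_\gamma$ be the one that does not contain the left boundary, and let $1_\gamma(\ell,s)$ be its indicator function at the point $(\ell+\frac12,s)$. Counting signed crossings, we find that $M_\ell$ is represented at time $s$ by

$$M_\ell(s)=\sum_\gamma\varepsilon_\gamma1_\gamma(\ell,s),\tag{2.15}$$

where $\varepsilon_\gamma=\pm1$ labels the orientation. The field contributes the factor $\prod_\gamma e^{b\varepsilon_\gamma T_\gamma}$, with $T_\gamma=\int_0^\beta1_\gamma(\ell_0,s)\,ds$.

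After normalization we have a probability measure, with expectation $\mathbb E$. The moments of (2.15) are the time-ordered correlation functions of $\langle\cdot\rangle$. The measure has two properties.

**(L.1)** Any two regions $I_\gamma$ are nested or disjoint. If they are nested, the inner one has $1_\gamma(0,s)=0$ for almost all $s$. Moreover $\sum_\gamma1_\gamma(0,s)\le1$.

**(L.2)** Given the history, the $\varepsilon_\gamma$ are independent, with means $\tanh(bT_\gamma)\ge0$.

The last two assertions of (L.1) hold because at most one curve passes through the site $0$ at a given time.

**Lemma 2.5.** *Let $\ell_0=0$. Along every sequence $L,\beta\to\infty$, $b\to0$ we have $\langle\sigma_0^3\rangle\to0$.*

*Proof.* Passing to a subsequence, we may assume that the Gibbs states converge to a ground state $\omega$. Put $\xi_\ell=PM_\ell\Omega$ and $\xi_\infty=Q^3\Omega$. Since $\omega(\sigma_0^3)=\langle\Omega,\xi_0\rangle$, it suffices to show that $\xi_0=0$.

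We first absorb the field, as in Griffiths' ghost spin construction [12]. Mark each curve independently with probability $\tanh(bT_\gamma)$. Give the marked curves the sign $+1$ and the others fair independent signs. This reproduces (L.2).

By (L.1), no marked region lies inside another region. We replace the marked regions by their union, which from now on counts as a single region. Then (L.1) and (2.15) still hold. Given the regions, all signs except that of the union are fair and independent.

For $T>0$ set

$$u_\gamma(\ell)=\frac1T\int_0^T1_\gamma(\ell,s)\,ds,\qquad\bar M_\ell=\sum_\gamma\varepsilon_\gamma u_\gamma(\ell).$$

Recall that $e^{-sH_\omega}\to P$ strongly. If $T\to\infty$ slowly enough along our sequence, then for all $\ell,\ell',k$ we have $\mathbb E\bar M_\ell^k\to\langle\Omega,(PM_\ell P)^k\Omega\rangle$ and

$$\mathbb E\sum_\gamma u_\gamma(\ell)u_\gamma(\ell')=\mathbb E\,\bar M_\ell\bar M_{\ell'}\to\langle\xi_\ell,\xi_{\ell'}\rangle.\tag{2.16}$$

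These scalar products are real, since all time-ordered correlations of (2.15) are real. As $|\bar M_\ell|\le\ell+1$, we also have

$$\mathbb E\prod_\gamma\cos2\pi u_\gamma(\ell)=\mathbb E\cos2\pi\bar M_\ell\to\langle\Omega,\cos(2\pi PM_\ell P)\Omega\rangle .$$

By Lemmas 2.3 and 2.4 the right side tends to $1$ as $\ell\to\infty$. Hence we can let $\ell^*\to\infty$ so slowly that $a_\gamma=u_\gamma(\ell^*)$ satisfies, for every $\ell$,

$$\mathbb E\sum_\gamma(u_\gamma(\ell)-a_\gamma)^2\to\|\xi_\ell-\xi_\infty\|^2,\qquad\mathbb E\prod_\gamma\cos2\pi a_\gamma\to1.\tag{2.17}$$

The second limit yields numbers $\eta\to0$ and events $\mathcal G$ of probability tending to one with the following property. On $\mathcal G$ each $a_\gamma$ is within $\eta$ of $0$, $\frac12$ or $1$, and the number of those near $\frac12$ is even.

On $\mathcal G$ we attach a sequence $y_\gamma$ to each $\gamma$ with $u_\gamma(0)>0$. If $a_\gamma$ is near $0$ or $1$, let $y_\gamma=u_\gamma$. Otherwise choose a second region $\gamma'$ with $a_{\gamma'}$ near $\frac12$. By (L.1), $I_\gamma$ does not lie inside $I_{\gamma'}$. We put

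$$y_\gamma=\begin{cases}u_\gamma-u_{\gamma'}&\text{if }I_{\gamma'}\subset I_\gamma,\\ u_\gamma+u_{\gamma'}&\text{if the two regions are disjoint.}\end{cases}$$

In all cases $0\le y_\gamma\le1$ and $y_\gamma(0)\ge u_\gamma(0)$. Moreover $y_\gamma(\ell^*)$ is within $2\eta$ of some $i_\gamma\in\{0,1\}$.

For $i=0,1$ define, along a further subsequence,

$$p^i_\ell=\lim\mathbb E\Big[1_{\mathcal G}\sum_{\gamma:\,i_\gamma=i}u_\gamma(0)y_\gamma(\ell)\Big],\qquad\pi^i=\lim\mathbb E\Big[1_{\mathcal G}\sum_{\gamma:\,i_\gamma=i}u_\gamma(0)\Big].$$

The random variable in the definition of $p^i_\ell$ has the form $\sum_\gamma W_\gamma u_\gamma(\ell)$, where $W_\gamma$ is independent of $\ell$ and $\sum_\gamma|W_\gamma|\le2$. By the Schwarz inequality and (2.16),

$$\Big|\sum_\ell z_\ell\,p^i_\ell\Big|\le2\Big\|\sum_\ell z_\ell\,\xi_\ell\Big\|$$

for all finite linear combinations. Thus $p^i_\ell=\langle\Phi^i,\xi_\ell\rangle$ for some $\Phi^i\in\mathcal H$.

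In the same way (2.17) gives $|p^i_\ell-i\pi^i|\le2\|\xi_\ell-\xi_\infty\|$. So $p^0_\infty=0$ and $p^1_\infty=\pi^1$. On the other hand, $0\le y_\gamma\le1$ implies

$$p^0_\ell\ge p^0_\infty,\qquad p^1_\ell\le p^1_\infty\qquad\text{for all }\ell.$$

Lemma 2.3 shows that $p_0^0=p_0^1=0$. Finally,

$$\|\xi_0\|^2=\lim\mathbb E\sum_\gamma u_\gamma(0)^2\le p_0^0+p_0^1=0.\qquad\text{QED}$$

**Lemma 2.6.** *Let $\ell_0$ be arbitrary. If $\langle\sigma_0^3\rangle\to0$ along a sequence $L,\beta\to\infty$, $b\to0$, then $\langle\sigma_x^3\rangle\to0$ for every $x$.*

*Proof.* By a *word* we mean a product of exactly one factor $\sigma_0^3$ and any number of operators $X_j$ and spectral projections of the $n_x$. Inserting a word $A$ into the trace adds some hops to the history, restricts some occupation numbers, and inserts one factor of the form (2.15). By (L.2) every history contributes a nonnegative amount. So $\langle A\rangle\ge0$.

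We show by induction on the length that $\langle A\rangle\to0$ for every word. For a spectral projection $\Pi$ of $n_x$ we have $0\le\langle\Pi A\rangle\le\langle A\rangle$.

Let $H'=H_L-bM_{\ell_0}$. The operator $H'+r_jX_j$ is obtained by deleting one term from (2.14), so the same expansion gives

$$0\le\big\langle e^{sH'}e^{-s(H'+r_jX_j)}A\big\rangle=\langle A\rangle-sr_j\langle X_jA\rangle+O(s^2).$$

For small $s>0$ the error is uniform along the sequence. Hence $\langle A\rangle\to0$ implies $\langle X_jA\rangle\to0$. Factors on the right are handled by taking adjoints.

It remains to note that $\sigma_x^3$ is a linear combination of words. Indeed,

$$\sigma^3_{x+1}-\sigma_x^3=[[B_{x+1,x},\sigma_x^3],B_{x,x+1}].$$

This settles (A). In (K) the operator $1-X_0$ exchanges the spins at $0$ and $1$ when $n_1=1$, so that $\sigma_1^3=1_{\{n_1=1\}}(1-X_0)\sigma_0^3(1-X_0)$. QED

### 2.4 Proof of Theorem 1.1

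It remains to pass from limits of Gibbs states to arbitrary ground states. We use a slow twist, averaged over its two directions as in [10].

**Lemma 2.7.** *Let $b>0$. If $\omega$ is a ground state of $H$ and $\omega'$ a ground state of $H-bM_\ell$, then $\omega(M_\ell)\le\omega'(M_\ell)$.*

*Proof.* After averaging over $c\mapsto-c$ we may assume that both states are even. Their product is a ground state of two copies of the chain, with fermions $c$ and $c'$. Its Hamiltonian $\mathbb H$ is the sum of $H$ on the first copy and $H-bM_\ell$ on the second.

Let $R>\max(\ell,x_0)$. Let $\theta_x$ equal $\pi/2$ for $x\le R$, decrease linearly to $0$ at $x=2R$, and vanish beyond. Let $\mathcal U_\pm$ be the local unitary which rotates each pair $(c_{x\alpha},c'_{x\alpha})$ through the angle $\pm\theta_x$. In (K) it also exchanges the two impurity spins.

On $[0,R]$ the even observables of the two copies are interchanged. On $[R,2R]$, after averaging over $\pm$, each hopping term is multiplied by $\cos(\theta_{x+1}-\theta_x)=1+O(R^{-2})$. By (1.2),

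$$0\le\tfrac12\sum_\pm(\omega\otimes\omega')\big(\mathcal U_\pm^*[\mathbb H,\mathcal U_\pm]\big)=b\,\omega'(M_\ell)-b\,\omega(M_\ell)+O(1/R).$$

Now let $R\to\infty$. QED

*Proof of Theorem 1.1.* Let $\omega$ be a ground state and fix $\ell$. By Lemma 2.7 there is a sequence $L,\beta\to\infty$, $b\to0$ such that the Gibbs states of $H_L-bM_\ell$ satisfy

$$\omega(M_\ell)\le\liminf\,\langle M_\ell\rangle .$$

For $\ell=0$, Lemma 2.5 gives $\omega(\sigma_0^3)\le0$. A rotated ground state is a ground state. Hence $\omega(\sigma_0^a)=0$ for all ground states.

For general $\ell$, every limit point of the Gibbs states is a ground state of $H$, so $\langle\sigma_0^3\rangle\to0$. Lemma 2.6 then gives $\omega(M_\ell)\le0$. As before, $\omega(M_\ell^a)=0$ for all ground states.

Applied to all unit vectors in $P\mathcal H$, this shows that $PM^a_\ell P=0$, and thus $Q^a=0$. By (2.12), $\omega([M_\ell^a,A])=0$ for every $A$ localized in $[0,\ell]$. This is the invariance under spin rotations. QED

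## 3 Low temperatures

### 3.1 Slowly varying perturbations

For finitely supported real sequences $b$ and $d$, put

$$W=\sum_xb_x\sigma_x^3+\sum_xd_xK_x,\qquad\Delta_\beta(W)=\limsup_{L\to\infty}\frac1\beta\log\frac{\operatorname{Tr}e^{-\beta(H_L-W)}}{\operatorname{Tr}e^{-\beta H_L}} .$$

A free moment would contribute a term of order $|b_0|$ to $\Delta_\beta(W)$. Theorem 1.1 allows us to exclude it.

**Lemma 3.1.** *Fix $N$ and let $\beta\ge R$. Suppose that $b$ has at most $N$ jumps, that $|b_x|\le N/R$, and that $b_x=0$ for $x>NR$. Suppose that $d_x\ge0$, that $d_x=0$ for $x<R/N$, and that $\sum_xd_x\le N/R$. Then, as $R\to\infty$, uniformly in $\beta$, $b$ and $d$,*

$$\Delta_\beta(W)\le\frac1{\pi v}\sum_xb_x^2+\frac{2v}\pi\sum_xd_x+o(1/R).\tag{3.1}$$

*Proof.* We first claim that KMS states of $H-W$ satisfy, uniformly as $R\to\infty$,

$$\sup_x|\omega(\sigma_x^3)|\to0,\qquad\sup_{x\ge R/N}|\omega(K_x)-2v/\pi|\to0.\tag{3.2}$$

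Consider a sequence of such states and of sites $x$. If $x$ stays bounded, every limit point is a ground state of $H$ by (2.1), and Theorem 1.1 applies.

If $x\to\infty$, we shift the states by $x$. By (2.1) every limit point is then a ground state of the homogeneous free chain on $\mathbb Z$. That ground state is unique and is the Fermi sea [8, Example 5.3.20]. In it $\sigma^3_x$ and $K_x$ have the expectations $0$ and $2v/\pi$. This proves (3.2).

Write $W=W_1+W_2$ for the two sums. For $0\le\theta\le1$ let $\omega_\theta$ be a KMS state of $H-\theta W_1$. The support of $b$ consists of at most $N$ intervals $I$ on which $b$ has a constant value $b_I$.

Fix $k\ge x_0$. On the first $2k$ sites of $I$ we use (3.2). On the remaining ones we use (2.6) and (2.7). This gives

$$\omega_\theta\Big(\sum_{x\in I}\sigma_x^3\Big)=\frac{2\theta b_I}{\pi v}|I|+O(1/k)+o(1).$$

Since $k$ is arbitrary,

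$$\omega_\theta(W_1)=\frac{2\theta}{\pi v}\sum_xb_x^2+o(1/R).$$

Integration over $\theta$ bounds $\Delta_\beta(W_1)$ by the first term of (3.1), up to $o(1/R)$.

By convexity, adding $W_2$ increases $\beta^{-1}\log\operatorname{Tr}$ by at most the expectation of $W_2$ in the Gibbs state of $H_L-W$. By (3.2) this yields the second term. QED

### 3.2 Proof of Theorem 1.2

We use the complex rotations of McBryan and Spencer [18], which Koma and Tasaki [15] adapted to lattice fermions. Here the rotation also depends on time.

Put $S^\pm=\frac12(\sigma_0^1\pm i\sigma_0^2)$. By rotation invariance,

$$C_{L,\beta}(\tau)=\frac{2\operatorname{Tr}\big(e^{-(\beta-\tau)H_L}S^-e^{-\tau H_L}S^+\big)}{\operatorname{Tr}e^{-\beta H_L}}.$$

Let $a(x,s)$ be real, $\beta$-periodic and piecewise $C^1$ in $s$, of bounded support in $x$, and independent of $x$ for $x\le x_0$. Put $A(s)=\sum_xa(x,s)\sigma_x^3$. Then

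$$e^{A(s)}S^\pm e^{-A(s)}=e^{\pm2a(0,s)}S^\pm.$$

The operator $e^{A(s)}e^{-(s-s')H_L}e^{-A(s')}$ is the imaginary-time propagator generated by $e^{A}H_Le^{-A}-\partial_sA$. The self-adjoint part of this generator is $H_L-W(s)$, with

$$b_x=\partial_sa(x,s),\qquad d_x=\cosh\big(a(x+1,s)-a(x,s)\big)-1.$$

We insert $e^{-A}e^{A}$ on both sides of $S^\pm$ and approximate the propagators by products of exponentials. Then we apply Hölder's inequality and the bound $\|e^{-Y}\|_p\le\|e^{-\operatorname{Re}Y}\|_p$ for Schatten norms [7, Theorem IX.3.1]. With Fatou's lemma this gives

$$\limsup_{L\to\infty}C_{L,\beta}(\tau)\le2\exp\Big(2a(0,0)-2a(0,\tau)+\int_0^\beta\Delta_\beta(W(s))\,ds\Big).\tag{3.3}$$

It remains to choose $a$. The functional

$$\mathcal I(f)=\int_0^\infty\big(f(u)^2+u^{-2}(1-f(u))^2\big)\,du$$

equals $\pi/2$ for $f(u)=(1+u^2)^{-1}$. So there is a step function $f$ with values in $[0,1]$, equal to $1$ near $0$ and to $0$ near infinity, such that $\mathcal I(f)\le\pi/2+\eta/4$. Define

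$$\psi(x,s)=\log|s|+\int_0^{x/(v|s|)}\frac{1-f(u)}u\,du,$$

extended by continuity to $s=0$. Then $\psi\ge\log|s|$, and

$$\partial_s\psi=\frac{f(x/v|s|)}s,\qquad\partial_x\psi=\frac{1-f(x/v|s|)}x.$$

Let $\tau_0$ be large and $2\tau_0<\tau\le\beta/2$. Let $a_0$ be $\psi$ truncated to the range $[\log\tau_0,\log(\tau/2)]$, minus $\log(\tau/2)$. Then $a_0$ vanishes for $|s|\ge\tau/2$, and it is independent of $x$ for $x\le x_0$. We take

$$a(x,s)=a_0(x,s)-a_0(x,s-\tau),$$

continued periodically. The two terms have disjoint supports in time. With $\Lambda=\log(\tau/2\tau_0)$,

$$2a(0,0)-2a(0,\tau)=-4\Lambda .$$

For $|s|\le\tau_0$ the norm of $W(s)$ is bounded independently of $\tau$. For $\tau_0\le|s|\le\tau/2$, Lemma 3.1 applies with $R=|s|$ and with $N$ depending only on $f$ and $v$. The truncation can only decrease the derivatives of $\psi$. Hence

$$\sum_xb_x^2\le\frac v{|s|}\Big(\int f^2du+o(1)\Big),\qquad\sum_xd_x\le\frac1{2v|s|}\Big(\int\frac{(1-f)^2}{u^2}du+o(1)\Big).$$

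If $\tau_0$ is large enough, (3.1) gives

$$\Delta_\beta(W(s))\le\frac{\mathcal I(f)+o(1)}{\pi|s|}\le\Big(\frac12+\frac\eta4\Big)\frac1{|s|}.$$

The same bounds hold around $s=\tau$. The integral in (3.3) is therefore at most $(2+\eta)\Lambda+C$. This proves (1.3) for $\tau>2\tau_0$. For smaller $\tau$ we use $C_{L,\beta}\le1$.

Finally, $C_{L,\beta}(\tau)=C_{L,\beta}(\beta-\tau)$. Taking $\eta=1/2$ in (1.3) and using Fatou's lemma, we obtain

$$\chi(\beta)\le2C_{1/2}\int_0^\infty(1+\tau)^{-3/2}d\tau\qquad\text{for all }\beta>0.\qquad\text{QED}$$

## References

[1] M. Aizenman, H. Duminil-Copin and S. Warzel, Dimerization and Néel order in different quantum spin chains through a shared loop representation, Ann. Henri Poincaré 21 (2020), 2737.

[2] M. Aizenman and B. Nachtergaele, Geometric aspects of quantum spin states, Commun. Math. Phys. 164 (1994), 17.

[3] P. W. Anderson, Localized magnetic states in metals, Phys. Rev. 124 (1961), 41.

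[4] P. W. Anderson, Infrared catastrophe in Fermi gases with local scattering potentials, Phys. Rev. Lett. 18 (1967), 1049.

[5] N. Andrei, Diagonalization of the Kondo Hamiltonian, Phys. Rev. Lett. 45 (1980), 379.

[6] G. Benfatto, G. Gallavotti and I. Jauslin, Kondo effect in a fermionic hierarchical model, J. Stat. Phys. 161 (2015), 1203.

[7] R. Bhatia, *Matrix Analysis*, Springer, 1997.

[8] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.

[9] S. Coleman, There are no Goldstone bosons in two dimensions, Commun. Math. Phys. 31 (1973), 259.

[10] J. Fröhlich and C. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, Commun. Math. Phys. 81 (1981), 277.

[11] G. Gallavotti and I. Jauslin, Kondo effect in the hierarchical s-d model, J. Stat. Phys. 161 (2015), 1231.

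[12] R. B. Griffiths, Correlations in Ising ferromagnets II, J. Math. Phys. 8 (1967), 484.

[13] F. Hiroshima and H. Spohn, Ground state degeneracy of the Pauli-Fierz Hamiltonian with spin, Adv. Theor. Math. Phys. 5 (2001), 1091.

[14] J. Kondo, Resistance minimum in dilute magnetic alloys, Prog. Theor. Phys. 32 (1964), 37.

[15] T. Koma and H. Tasaki, Decay of superconducting and magnetic correlations in one- and two-dimensional Hubbard models, Phys. Rev. Lett. 68 (1992), 3248.

[16] E. H. Lieb and D. C. Mattis, Theory of ferromagnetism and the ordering of electronic energy levels, Phys. Rev. 125 (1962), 164.

[17] D. C. Mattis, Symmetry of ground state in a dilute magnetic metal alloy, Phys. Rev. Lett. 19 (1967), 1478.

[18] O. A. McBryan and T. Spencer, On the decay of correlations in SO(n)-symmetric ferromagnets, Commun. Math. Phys. 53 (1977), 299.

[19] P. Nozières, A "Fermi-liquid" description of the Kondo problem at low temperatures, J. Low Temp. Phys. 17 (1974), 31.

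[20] G. Szegő, *Orthogonal Polynomials*, 4th ed., American Mathematical Society, 1975.

[21] E. C. Titchmarsh, *The Theory of Functions*, 2nd ed., Oxford University Press, 1939.

[22] A. M. Tsvelick and P. B. Wiegmann, Exact results in the theory of magnetic alloys, Adv. Phys. 32 (1983), 453.

[23] K. G. Wilson, The renormalization group: critical phenomena and the Kondo problem, Rev. Mod. Phys. 47 (1975), 773.
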